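\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\indeg}{indeg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}

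\title[Derivation modules of finite projective dimension]{When does the derivation module of a graded ring have finite projective dimension?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the graded case of the Herzog--Vasconcelos conjecture. A Noetherian positively graded algebra over a field of characteristic zero is a polynomial ring whenever its module of derivations has finite projective dimension. This extends Hochster's theorem on the Zariski--Lipman conjecture, which treats projective dimension zero. We give applications to quasi-homogeneous singularities, normal modules and polarized varieties. For a complex variety with no grading whose tangent sheaf has projective dimension at most $n$, we show that every component of the singular locus has codimension at most $n+2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic zero and let $B$ be a $K$-algebra essentially of finite type. We write $\Omega_B$ for the module of K\"ahler differentials over $K$ and $\Der(B)=\Hom_B(\Omega_B,B)$ for the module of $K$-derivations. When $B$ is regular, $\Der(B)$ is projective. Two classical conjectures concern the converse.

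\begin{conjecture}\label{conj}
Assume that $B$ is local.
\begin{itemize}
\item[\rm (1)] {\rm (Zariski--Lipman \cite{Lip})} If $\Der(B)$ is free, then $B$ is regular.
\item[\rm (2)] {\rm (Herzog--Vasconcelos \cite{Her,Vas})} If $\pd_B\Der(B)<\infty$, then $\Der(B)$ is free.
\end{itemize}
\end{conjecture}

Hochster \cite{Hoc} proved (1) for positively graded algebras in 1977. \emph{Does his theorem remain true when freeness is weakened to finite projective dimension?}

To the best of our knowledge, the answer was known only for special classes. Herzog \cite{Her} treated quasi-homogeneous complete intersections with an isolated singularity. M\"uller and Patil \cite{MP} treated Buchsbaum simplicial affine semigroup rings. Jorge-P\'erez and Miranda-Neto \cite{JM} studied (2) under additional homological hypotheses, particularly in depth three. Our main theorem answers the question for every positively graded algebra.

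\begin{theorem}[Theorem \ref{thm:main}]\label{A}
Let $R=\bigoplus_{i\ge0}R_i$ be a Noetherian graded ring with $R_0=K$. If $\pd_R\Der(R)<\infty$, then $R$ is a polynomial ring over $K$.
\end{theorem}

The starting point is an argument of Miyashita \cite[Section 3]{Miy}, who showed that pseudo-Gorenstein rings with a large canonical trace ideal are often Gorenstein. He takes an element of the trace ideal whose degree is the least positive degree of $R$, and writes it as a sum of values of homomorphisms. Comparing degrees then shows that some homomorphism takes a unit value, so the module has a free summand.

We apply this argument to $\Omega_R$. Its trace ideal always contains the graded maximal ideal $\mm$, because $\mm$ is the image of the Euler derivation $\theta\colon\Omega_R\to R$. The comparison of degrees splits off a variable as soon as $\theta\in\mm\Der(R)$. The main task is to deduce this membership from finite projective dimension. For that we prove the following statement, in which $\omega_R$ is the module of reflexive forms of top degree.

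\begin{theorem}[Theorem \ref{thm:euler}]\label{B}
Let $R$ be a Noetherian positively graded normal domain of dimension $d\ge1$ with $R_0=K$. Then the map
\[
\Ext^d_R(K,\omega_R)\longrightarrow\Ext^d_R(K,\Hom_R(\Omega_R,\omega_R))
\]
induced by $\theta$ is not injective.
\end{theorem}

Theorem \ref{A} also gives Conjecture \ref{conj} at every quasi-homogeneous point of a variety (Corollary \ref{cor:local}). We do not settle the conjecture for arbitrary local rings. In that generality we prove the following restriction, by a separate geometric argument.

\begin{theorem}[Theorem \ref{thm:ungraded}]\label{C}
Let $B$ be the local ring of a complex variety at the generic point of an irreducible component of its singular locus. If $\pd_B\Der(B)<\infty$, then $B$ is Gorenstein and $\pd_B\Der(B)=\dim B-2$.
\end{theorem}

When $\Der(B)$ is free, this recovers the theorem of van Straten and Steenbrink \cite{vSS} and Flenner \cite{Fle} that Conjecture \ref{conj}~(1) holds if the singular locus has codimension at least three.

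\subsection*{Outline}
Section \ref{sec:pre} gathers the facts we need about differential forms and modules of finite projective dimension. In Section \ref{sec:main} we prove a splitting criterion for graded modules, then Theorem \ref{B}, and then Theorem \ref{A}. Section \ref{sec:app} contains consequences of Theorem \ref{A} and the proof of Theorem \ref{C}.

\begin{setup}\label{setup}
The letter $K$ always denotes a field of characteristic zero. The ring $R=\bigoplus_{i\ge0}R_i$ is commutative and Noetherian with $R_0=K$. We put $\mm=\bigoplus_{i>0}R_i$ and identify $R/\mm$ with $K$. If $R\ne K$, then $\indeg(\mm)$ is the least $i>0$ with $R_i\ne0$. For a module $M$ over a ring $B$ we write $M^*=\Hom_B(M,B)$. Derivations and differentials are taken over $K$, and $\Omega^p_B=\bigwedge^p\Omega_B$.
\end{setup}

\section{Preliminaries}\label{sec:pre}

The results of this section are known. We include short proofs in the forms that we use.

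\subsection{The Euler derivation and its Koszul complex}

\begin{definition}
The \emph{Euler derivation} $\theta\in\Der(R)$ is given by $\theta(f)=if$ for $f\in R_i$. We also view it as the $R$-linear map $\Omega_R\to R$ that sends $df$ to $\theta(f)$. Contraction with $\theta$ is the $R$-linear antiderivation $\iota\colon\Omega_R^p\to\Omega_R^{p-1}$ extending this map. It satisfies $\iota^2=0$.
\end{definition}

\begin{lemma}\label{lem:cartan}
The following sequence of $R$-modules is exact:
\[
\cdots\xrightarrow{\ \iota\ }\Omega_R^2\xrightarrow{\ \iota\ }\Omega_R^1\xrightarrow{\ \iota\ }R\longrightarrow K\longrightarrow0.
\]
\end{lemma}

\begin{proof}
Grade the forms by $\deg(df)=\deg f$. By Cartan's formula, $\iota\circ d+d\circ\iota$ is multiplication by $i$ on forms of internal degree $i$. Since $K$ has characteristic zero, the sequence is exact in each positive internal degree. In degree zero it is $0\to R_0\to K\to0$.
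\end{proof}

\subsection{Normality and forms of top degree}

Let $B$ be a normal domain essentially of finite type over $K$, and let $d$ be the rank of $\Omega_B$. We put $\omega_B=(\Omega_B^d)^{**}$. This is the canonical module of $B$.

\begin{lemma}[cf.\ \cite{Lip,Her}]\label{lem:normal}
Let $B$ be essentially of finite type over $K$, and suppose that $\Der(B)$ has a finite resolution by finitely generated free modules. Then $B$ is normal. If $B$ is a domain, then $\omega_B\cong B$.
\end{lemma}

\begin{proof}
Let $\pp$ be a prime with $\depth B_\pp=0$. Dualizing a finite presentation $F_1\to F_0\to\Omega_{B_\pp}\to0$ gives an exact sequence
\[
0\to\Der(B_\pp)\to F_0^*\to F_1^*\to C\to0.
\]
The module $C$ has finite projective dimension, so it is free by the Auslander--Buchsbaum formula. Hence $F_0^*\to F_1^*$ is given in suitable bases by a diagonal matrix of zeros and ones, and $\Omega_{B_\pp}$ is free. In characteristic zero this implies that $B_\pp$ is regular \cite[Tag 00TX]{Sta}, and so it is a field. Therefore $B$ is reduced.

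Next let $\depth B_\pp=1$. The module $\Der(B_\pp)$ embeds in a free module, so it is free by the same formula. A reduced local ring essentially of finite type over $K$ with free derivation module is normal \cite[Theorem 1]{Lip}. Thus $B_\pp$ is a discrete valuation ring, and $B$ is normal by Serre's criterion.

Suppose that $B$ is a domain. The divisor class of a finitely generated module is additive on exact sequences \cite[Chapter VII, \S4.7]{Bou}, so the class of $\Der(B)$ is zero. Since $\Omega_B$ is free in codimension one with dual $\Der(B)$, the class of $\omega_B$ is also zero. Hence $\omega_B\cong B$.
\end{proof}

\begin{lemma}\label{lem:trace}
Assume that $R$ is a normal domain of dimension $d\ge1$. Let $x_1,\dots,x_d$ be a homogeneous system of parameters, and put $A=K[x_1,\dots,x_d]$ and $\nu=dx_1\wedge\dots\wedge dx_d$. There is an $A$-linear map $t\colon\omega_R\to A$ with $t(\nu)\in K\setminus\{0\}$.
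\end{lemma}

\begin{proof}
Let $L/F$ be the extension of fraction fields of $A\subseteq R$. Every element of $\omega_R$ is uniquely of the form $g\nu$ with $g\in L$. Put $t(g\nu)=\Tr_{L/F}(g)$. Then $t(\nu)=[L:F]\ne0$. It remains to show that $t(g\nu)\in A_\pp$ for every height one prime $\pp$ of $A$.

Let $\qq$ be a prime of $R$ over $\pp$. Choose uniformizers $s$ of $R_\qq$ and $z$ of $A_\pp$, and write $z=us^e$ with $u$ a unit. Let $y_2,\dots,y_d\in A_\pp$ lift a transcendence basis of the residue field, and put $\eta=dy_2\wedge\dots\wedge dy_d$. Then $dz\wedge\eta$ is a basis of $\Omega^d_{A_\pp}$ and $ds\wedge\eta$ is a basis of $\Omega^d_{R_\qq}$. Since $dz=s^{e-1}(eu\,ds+s\,du)$, the form $\nu$ is a unit multiple of $s^{e-1}ds\wedge\eta$. Thus $g\in s^{1-e}R_\qq$.

The residue characteristic is zero, so the different has exponent $e-1$ at $\qq$ \cite[Chapter III, Proposition 13]{Ser}. As $\qq$ was arbitrary, $g$ lies in the inverse different of $R\otimes_AA_\pp$ over $A_\pp$. Hence $\Tr_{L/F}(g)\in A_\pp$.
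\end{proof}

\subsection{Minimal generators of modules of finite projective dimension}

The next lemma comes from the computation of Bass numbers of perfect complexes; see \cite{Fox}.

\begin{lemma}\label{lem:inj}
Let $N$ be a finitely generated graded $R$-module of finite projective dimension, and let $v\in N\setminus\mm N$. The map $R\to N$ sending $1$ to $v$ induces an injection $\Ext^i_R(K,R)\to\Ext^i_R(K,N)$ for every $i$.
\end{lemma}

\begin{proof}
Let $G$ be a finite graded free resolution of $N$, and let $I$ be an injective resolution of $R$. Then $I\otimes_RG$ is a bounded below cochain complex of injective modules that is quasi-isomorphic to $N$. Put $V=\Hom_R(K,I)$, a complex of $K$-vector spaces with cohomology $\Ext_R(K,R)$. The modules $\Ext_R^i(K,N)$ are the cohomology of
\[
\Hom_R(K,I\otimes_RG)\cong V\otimes_RG\cong V\otimes_K(G/\mm G).
\]
Lift $v$ to $G_0$ and let $\bar v$ be its image in $G_0/\mm G_0$. The map in question is induced by $a\mapsto a\otimes\bar v$. The class of $\bar v$ in $H_0(G/\mm G)=N/\mm N$ is nonzero, so the K\"unneth formula gives the injectivity.
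\end{proof}

\section{The Euler derivation and the projective dimension of the derivation module}\label{sec:main}

We keep Setup \ref{setup}. We begin with a splitting criterion for arbitrary graded modules. The comparison of degrees in its proof follows \cite[Section 3]{Miy}. A condition on $\Ext$ takes the place of the hypotheses used there, namely a regular sequence in the trace ideal and a one-dimensional initial component.

\begin{lemma}\label{lem:split}
Let $M$ be a finitely generated graded $R$-module with $\pd_RM^*<\infty$. Let $\varphi\in M^*$ and $y\in M$ be homogeneous, and assume the following:
\begin{itemize}
\item[\rm (1)] $\varphi(y)$ is a nonzero element of $R_{\indeg(\mm)}$;
\item[\rm (2)] for some $i$, the map $\Ext^i_R(K,R)\to\Ext^i_R(K,M^*)$ induced by $1\mapsto\varphi$ is not injective.
\end{itemize}
Then there is a homogeneous $\psi\in M^*$ with $\psi(y)=1$. In particular, $Ry$ is a free summand of $M$.
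\end{lemma}

\begin{proof}
By (2) and Lemma \ref{lem:inj}, we have $\varphi\in\mm M^*$. Write $\varphi=\sum_ja_j\varphi_j$ with nonzero homogeneous $a_j\in\mm$ and $\varphi_j\in M^*$ such that $\deg a_j+\deg\varphi_j=\deg\varphi$. By (1), there is an index $j$ with $\varphi_j(y)\ne0$. For this index,
\[
\deg\varphi_j(y)=\indeg(\mm)-\deg a_j\le0.
\]
Thus $\varphi_j(y)\in K\setminus\{0\}$, and we take $\psi=\varphi_j(y)^{-1}\varphi_j$.
\end{proof}

The next theorem will supply condition (2) for the Euler derivation.

\begin{theorem}[Theorem \ref{B}]\label{thm:euler}
Assume that $R$ is a normal domain of dimension $d\ge1$. Define
\[
\Theta\colon\omega_R\longrightarrow\Hom_R(\Omega_R,\omega_R),\qquad\Theta(w)(\alpha)=\iota(\alpha)w.
\]
Then $\Theta_*=\Ext^d_R(K,\Theta)$ is not injective.
\end{theorem}

\begin{proof}
Put $W=\Omega^d_R/\iota(\Omega_R^{d+1})$. By Lemma \ref{lem:cartan} there is an exact sequence
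\begin{equation}\label{eq:yoneda}
0\longrightarrow W\xrightarrow{\ j\ }\Omega_R^{d-1}\longrightarrow\cdots\longrightarrow\Omega_R^0\longrightarrow K\longrightarrow0,
\end{equation}
where $j$ is induced by $\iota$. Let $\varepsilon\in\Ext^d_R(K,W)$ be its Yoneda class. The module $\Omega_R^{d+1}$ is torsion and $\omega_R$ is torsion-free. Hence the natural map $\gamma\colon\Omega_R^d\to\omega_R$ kills $\iota(\Omega_R^{d+1})$ and induces $\bar\gamma\colon W\to\omega_R$. Put
\[
\sigma=\bar\gamma_*(\varepsilon)\in\Ext^d_R(K,\omega_R).
\]
We show that $\sigma\ne0$ and $\Theta_*(\sigma)=0$.

Take $A$, $\nu$ and $t$ as in Lemma \ref{lem:trace}. Restricting Yoneda extensions to $A$ and pushing out along $t$ gives a homomorphism
\[
\rho\colon\Ext^d_R(K,\omega_R)\longrightarrow\Ext^d_A(K,A).
\]
The complex $(\Omega_A^\bullet,\iota)$ is the Koszul complex on the elements $\deg(x_i)x_i$. It is therefore the minimal free resolution of $K$ over $A$, and
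\[
\Ext^d_A(K,A)=\Hom_A(\Omega_A^d,A)\otimes_AK.
\]
The inclusion $A\subseteq R$ preserves degrees, so the natural maps $\Omega_A^p\to\Omega_R^p$ commute with $\iota$. They form a comparison map from this resolution to \eqref{eq:yoneda}. Up to sign, $\rho(\sigma)$ is thus represented by the composite
\[
\Omega_A^d\longrightarrow W\xrightarrow{\ \bar\gamma\ }\omega_R\xrightarrow{\ t\ }A.
\]
This composite sends the basis element $\nu$ to a unit. Hence $\rho(\sigma)\ne0$, and so $\sigma\ne0$.

Now define an $R$-linear map
\[
H\colon\Omega_R^{d-1}\longrightarrow\Hom_R(\Omega_R,\omega_R),\qquad H(\eta)(\alpha)=\gamma(\alpha\wedge\eta).
\]
For $\alpha\in\Omega_R$ and $\xi\in\Omega_R^d$ we have
\[
\iota(\alpha\wedge\xi)=\iota(\alpha)\xi-\alpha\wedge\iota(\xi).
\]
The left side is killed by $\gamma$, so $H(\iota(\xi))(\alpha)=\iota(\alpha)\gamma(\xi)$. In other words,
\begin{equation}\label{eq:square}
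H\circ j=\Theta\circ\bar\gamma.
\end{equation}
The sequence \eqref{eq:yoneda} begins with $0\to W\to\Omega_R^{d-1}\to\operatorname{Coker}j\to0$. Hence $\varepsilon$ lies in the image of the connecting map $\Ext_R^{d-1}(K,\operatorname{Coker}j)\to\Ext^d_R(K,W)$, and $j_*(\varepsilon)=0$. By \eqref{eq:square}, we obtain $\Theta_*(\sigma)=H_*j_*(\varepsilon)=0$.
\end{proof}

\begin{remark}
For $d=2$, the class $\sigma$ is that of Auslander's fundamental sequence. Its description by the Euler derivation is known; see Martsinkovsky \cite{Mar}. The Euler derivation is also central to the work of Avramov and Herzog \cite{AH} on free resolutions of $\Omega_R$ itself.
\end{remark}

Combining Lemma \ref{lem:split} with Theorem \ref{thm:euler} gives the main result.

\begin{theorem}[Theorem \ref{A}]\label{thm:main}
The following conditions are equivalent:
\begin{itemize}
\item[\rm (1)] $\pd_R\Der(R)<\infty$;
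\item[\rm (2)] $\Der(R)$ is free;
\item[\rm (3)] $R$ is a polynomial ring over $K$ in homogeneous variables.
\end{itemize}
\end{theorem}

\begin{proof}
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are clear. We prove (1)$\Rightarrow$(3) by induction on $d=\dim R$.

The minimal graded free resolution of $\Der(R)$ is finite, so $R$ is normal by Lemma \ref{lem:normal}. Since $R_0$ is a field, $R$ has no nontrivial idempotents, and so it is a domain. If $d=0$, then $R=K$. Assume that $d\ge1$.

By Lemma \ref{lem:normal} there is an isomorphism $\omega_R\cong R$. It identifies $\Theta$ with the map $R\to\Der(R)$ sending $1$ to $\theta$. By Theorem \ref{thm:euler}, this map is not injective on $\Ext^d_R(K,-)$. Choose $0\ne x\in R_{\indeg(\mm)}$. Then $\theta(x)=\indeg(\mm)\,x\ne0$, so Lemma \ref{lem:split} applies with $M=\Omega_R$, $\varphi=\theta$ and $y=dx$. It gives a homogeneous derivation $\partial$ with $\partial(x)=1$.

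The derivation $\partial$ has negative degree, so it is locally nilpotent. The slice theorem \cite[Proposition 1.3.21]{Ess} states that a $\mathbb Q$-algebra with a locally nilpotent derivation $\partial$ and an element $x$ with $\partial(x)=1$ is the polynomial ring in $x$ over $\ker\partial$. Thus $R=S[x]$, where $S=\ker\partial\cong R/xR$ is a Noetherian graded ring of dimension $d-1$ with $S_0=K$. We have
\[
\Der(R)\cong(\Der(S)\otimes_SR)\oplus R.
\]
Hence $\Der(S)\otimes_SR$ has finite projective dimension over $R$. The element $x$ is a nonzerodivisor on this module and on $R$. Reducing a finite free resolution modulo $x$ gives $\pd_S\Der(S)<\infty$. By induction $S$ is a polynomial ring in homogeneous variables, and so is $R$.
\end{proof}

\begin{remark}
The hypothesis on the characteristic is needed. In characteristic $p$, the graded ring defined by $xy-z^p$ is singular, yet its derivation module is free with basis $\partial_z$ and $x\partial_x-y\partial_y$; see \cite{Lip}.

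The module $\Der(R)$ cannot be replaced by $\Omega_R$ or $\Omega_R^{**}$. For $R=K[x,y,z,w]/(xy-zw)$, the module $\Omega_R$ is reflexive of projective dimension one.
\end{remark}

\section{Applications and the ungraded case}\label{sec:app}

\subsection{Consequences of the main theorem}

We first pass to local rings of varieties.

\begin{corollary}\label{cor:local}
Let $B$ be the local ring of a $K$-rational point on a scheme of finite type over $K$. Assume that $\widehat B$ is isomorphic, as a $K$-algebra, to the $\mm$-adic completion of a ring $R$ as in Setup \ref{setup}. If $\pd_B\Der(B)<\infty$, then $B$ is regular.
\end{corollary}

\begin{proof}
Derivations are continuous for the adic topology. Hence both $\Der(B)\otimes_B\widehat B$ and $\Der(R)\otimes_R\widehat R$ are isomorphic to the module of $K$-derivations of $\widehat B\cong\widehat R$. By faithful flatness, $\Der(R)_\mm$ has finite projective dimension. Since $\Der(R)$ is graded, $\pd_R\Der(R)<\infty$. By Theorem \ref{thm:main}, $\widehat B$ is a power series ring.
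\end{proof}

\begin{remark}
Over an algebraically closed field, Corollary \ref{cor:local} applies at every closed point of a normal toric variety or a Schubert variety. By Luna's slice theorem, it also applies at every closed point of the quotient of a smooth affine variety by a reductive group.
\end{remark}

Write $R=P/I$, where $P$ is a positively graded polynomial ring in $n$ variables and $I$ is a graded ideal. The normal module $N=\Hom_R(I/I^2,R)$ and the module $T^1(R)$ of first-order deformations are related by the exact sequence
\begin{equation}\label{eq:T1}
0\longrightarrow\Der(R)\longrightarrow R^n\longrightarrow N\longrightarrow T^1(R)\longrightarrow0.
\end{equation}
Vasconcelos \cite{Vas} conjectured that $\pd_RN<\infty$ forces $R$ to be a complete intersection; see \cite{DHM} for a partial result. The next corollary confirms this for graded algebras with $T^1(R)=0$.

\begin{corollary}
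If both $N$ and $T^1(R)$ have finite projective dimension over $R$, then $R$ is a polynomial ring. In particular, $\pd_RT^1(R)=\infty$ for every singular graded complete intersection $R$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to \eqref{eq:T1}. For a complete intersection, $N$ is free.
\end{proof}

We also obtain a characterization of projective space.

\begin{corollary}
Assume that $K$ is algebraically closed. Let $X$ be an integral projective variety of dimension $n\ge1$ with an ample line bundle $L$, and put $R=\bigoplus_{i\ge0}H^0(X,L^i)$. Then $\pd_R\Der(R)<\infty$ if and only if $(X,L)\cong(\mathbb P^n,\cO(1))$.
\end{corollary}

\begin{proof}
Suppose that $\pd_R\Der(R)<\infty$. By Theorem \ref{thm:main}, $R=K[x_0,\dots,x_n]$ with homogeneous variables $x_j$. Consider the point of $X=\Proj R$ at which all variables except $x_j$ vanish. For every large $i$, some section of $L^i$ is nonzero there, so $R_i$ contains a power of $x_j$. Hence $\deg x_j=1$ for all $j$, and $(X,L)\cong(\mathbb P^n,\cO(1))$. The converse is clear.
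\end{proof}

\subsection{A bound without a grading}

From now on $K=\mathbb C$. We use four known facts.
\begin{itemize}
\item[(a)] A normal variety $X$ has a projective resolution $\pi\colon Y\to X$ that is an isomorphism over the smooth locus, for which the reduced preimage $E$ of the singular locus is a simple normal crossing divisor, and such that every vector field on $X$ lifts to a section of $T_Y(-\log E)$ \cite[Corollary 4.7]{GKK}.
\end{itemize}
For the other three, let $\pi\colon Y\to X$ be a projective resolution of a normal variety of dimension $c\ge2$. Assume that it is an isomorphism away from one point, whose reduced fibre is a simple normal crossing divisor $E=\bigcup E_i$.
\begin{itemize}
\item[(b)] We have $H^q_E(Y,\cO_Y)=0$ for $q\le c-1$, and $H^q_E(Y,\Omega^1_Y(\log E))=0$ for $q\le c-2$. These are the dual forms of Grauert--Riemenschneider vanishing and of Steenbrink's theorem that $R^s\pi_*(\Omega_Y^r(\log E)(-E))=0$ for $r+s>c$ \cite{Ste}.
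\item[(c)] The connecting map of the residue sequence
\[
0\to\Omega_Y^1\to\Omega_Y^1(\log E)\to\textstyle\bigoplus_i\cO_{E_i}\to0
\]
sends a family of constants $(a_i)$ to a fixed nonzero multiple of $\sum_ia_ic_1(\cO_Y(E_i))\in H^1(Y,\Omega_Y^1)$.
\item[(d)] A divisor supported on $E$ that has degree zero on every curve in $E$ is zero \cite[Lemma 3.39]{KM}.
\end{itemize}

The proof below adapts the residue method of \cite{vSS}, also used in \cite{GK}, from a free module to a finite free resolution.

\begin{theorem}[Theorem \ref{C}]\label{thm:ungraded}
Let $X$ be a complex variety, let $Z$ be an irreducible component of its singular locus, and let $B$ be the local ring of $X$ at the generic point of $Z$. If $n=\pd_B\Der(B)$ is finite, then $B$ is Gorenstein and $n=\dim B-2$.
\end{theorem}

\begin{proof}
Put $c=\dim B$. By Lemma \ref{lem:normal}, $B$ is a normal domain and $\omega_B\cong B$. Since $B$ is singular, $c\ge2$, and the reflexive module $\Der(B)$ has depth at least two. The Auslander--Buchsbaum formula gives
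\[
n\le\depth B-2\le c-2.
\]
If $n=c-2$, then $B$ is Cohen--Macaulay, and hence Gorenstein. We assume that $n\le c-3$ and derive a contradiction.

Shrink $X$ around the generic point of $Z$. We may then assume that $X$ is affine and normal with singular locus $Z$, and that its tangent sheaf has a free resolution $G$ of length $n$ whose differentials vanish on $Z$. Take $\pi\colon Y\to X$ and $E$ as in (a). Lifting vector fields gives a map of complexes $\pi^*G\to T_Y(-\log E)$, which is a quasi-isomorphism outside $E$.

Let $X'$ be the intersection of $X$ with $\dim Z$ general hyperplanes. Shrink $X'$ so that it is irreducible and meets $Z$ in exactly one point. Put $Y'=\pi^{-1}(X')$ and $E'=E\cap Y'$. By Bertini's theorem, $X'$ is normal of dimension $c$, and $Y'\to X'$ with the divisor $E'$ satisfies the hypotheses of (b)--(d). Put
\[
\cF=\Omega_Y^1(\log E)|_{Y'},\qquad\cG=(\pi^*G)|_{Y'},\qquad U=Y'\setminus E'.
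\]
We have a map $\lambda\colon\cG\to\cF^\vee$ that is a quasi-isomorphism on $U$, and an exact sequence
\begin{equation}\label{eq:conormal}
0\longrightarrow\cO_{Y'}^{\oplus\dim Z}\longrightarrow\cF\longrightarrow\Omega^1_{Y'}(\log E')\longrightarrow0.
\end{equation}

By (b) and \eqref{eq:conormal}, $H^q_{E'}(Y',\cF)=0$ for $q\le c-2$. The free sheaf $\cG_j$ lies in cohomological degree $-j$, and $j+1\le c-2$ for $0\le j\le n$. Hence $H_{E'}^{j+1}(Y',\cG_j\otimes\cF)=0$ for all $j$, and so $\mathbb H^1_{E'}(Y',\cG\otimes\cF)=0$. It follows that the restriction map
\[
\mathbb H^0(Y',\cG\otimes\cF)\longrightarrow\mathbb H^0(U,\cG\otimes\cF)
\]
is surjective. Thus the inverse of $\lambda|_U$ extends to a morphism $s\colon\cF^\vee\to\cG$ in the derived category of $Y'$. The endomorphism $\lambda s$ of the vector bundle $\cF^\vee$ is the identity on $U$, and hence on $Y'$. Taking cohomology sheaves shows that $\cF^\vee$ is a direct summand of $\operatorname{Coker}(\cG_1\to\cG_0)$.

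The differentials of $\cG$ vanish on $E'$. Therefore $\cF^\vee|_{E'}$ is a direct summand of a free sheaf, and so is its dual $\cF|_{E'}$. By \eqref{eq:conormal}, the sheaf $\Omega^1_{Y'}(\log E')|_{E'}$ is globally generated. It thus has a global section whose residues $a_i\in H^0(E_i',\cO_{E_i'})=\mathbb C$ along the components $E'_i$ are not all zero.

Put $\mathcal J=\Omega^1_{Y'}(\log E')(-E')\subseteq\Omega^1_{Y'}$. The residue sequence has the quotient
\[
0\longrightarrow\Omega^1_{Y'}/\mathcal J\longrightarrow\Omega^1_{Y'}(\log E')|_{E'}\longrightarrow\textstyle\bigoplus_i\cO_{E_i'}\longrightarrow0.
\]
By (c), the class $\sum_ia_ic_1(\cO_{Y'}(E_i'))$ vanishes in $H^1(Y',\Omega^1_{Y'}/\mathcal J)$. The sheaf $\mathcal J$ maps to zero in $\Omega^1_{E_l'}$, so this class also vanishes in $H^1(E'_l,\Omega^1_{E_l'})$ for every $l$. Consequently
\[
\textstyle\sum_ia_i\,(E_i'\cdot\Gamma)=0\qquad\text{for every curve }\Gamma\subseteq E'.
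\]
These linear equations have integer coefficients and a nonzero complex solution, so they have a nonzero integer solution. This contradicts (d).
\end{proof}

\begin{remark}
Theorem \ref{thm:ungraded} proves Conjecture \ref{conj} for isolated complex singularities that are not Gorenstein. It leaves the case of a Gorenstein ring with $\pd_B\Der(B)=\dim B-2$, which in dimension two is the Zariski--Lipman problem itself. Corollary \ref{cor:local} excludes this case at quasi-homogeneous points. We have no argument that excludes it in general.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AH} L. L. Avramov and J. Herzog, \emph{Jacobian criteria for complete intersections. The graded case}, Invent. Math. \textbf{117} (1994), 75--88.

\bibitem{Bou} N. Bourbaki, \emph{Commutative Algebra, Chapters 1--7}, Springer, 1989.

\bibitem{DHM} S. Dey, R. Holanda and C. B. Miranda-Neto, \emph{Homological dimensions, the Gorenstein property, and special cases of some conjectures}, arXiv:2405.00152.

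\bibitem{Ess} A. van den Essen, \emph{Polynomial Automorphisms and the Jacobian Conjecture}, Progr. Math. 190, Birkh\"auser, 2000.

\bibitem{Fle} H. Flenner, \emph{Extendability of differential forms on non-isolated singularities}, Invent. Math. \textbf{94} (1988), 317--326.

\bibitem{Fox} H.-B. Foxby, \emph{Isomorphisms between complexes with applications to the homological theory of modules}, Math. Scand. \textbf{40} (1977), 5--19.

\bibitem{GK} P. Graf and S. J. Kov\'acs, \emph{An optimal extension theorem for $1$-forms and the Lipman--Zariski conjecture}, Doc. Math. \textbf{19} (2014), 815--830.

\bibitem{GKK} D. Greb, S. Kebekus and S. J. Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. \textbf{146} (2010), 193--219.

\bibitem{Her} J. Herzog, \emph{The module of differentials}, lecture notes, Workshop on Commutative Algebra and its Relation to Combinatorics and Computer Algebra, ICTP, Trieste, 1994.

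\bibitem{Hoc} M. Hochster, \emph{The Zariski--Lipman conjecture in the graded case}, J. Algebra \textbf{47} (1977), 411--424.

\bibitem{JM} V. H. Jorge-P\'erez and C. B. Miranda-Neto, \emph{Homological aspects of derivation modules and critical case of the Herzog--Vasconcelos conjecture}, Collect. Math. \textbf{73} (2022).

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.

\bibitem{Lip} J. Lipman, \emph{Free derivation modules on algebraic varieties}, Amer. J. Math. \textbf{87} (1965), 874--898.

\bibitem{Mar} A. Martsinkovsky, \emph{Almost split sequences and Zariski differentials}, Trans. Amer. Math. Soc. \textbf{319} (1990), 285--307.

\bibitem{Miy} S. Miyashita, \emph{When do pseudo-Gorenstein rings become Gorenstein?}, arXiv preprint, February 2025.

\bibitem{MP} G. M\"uller and D. P. Patil, \emph{The Herzog--Vasconcelos conjecture for affine semigroup rings}, Comm. Algebra \textbf{27} (1999), 3197--3200.

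\bibitem{Ser} J.-P. Serre, \emph{Local Fields}, Grad. Texts in Math. 67, Springer, 1979.

\bibitem{Sta} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\bibitem{Ste} J. H. M. Steenbrink, \emph{Vanishing theorems on singular spaces}, Ast\'erisque \textbf{130} (1985), 330--341.

\bibitem{vSS} D. van Straten and J. H. M. Steenbrink, \emph{Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg \textbf{55} (1985), 97--110.

\bibitem{Vas} W. V. Vasconcelos, \emph{The complete intersection locus of certain ideals}, J. Pure Appl. Algebra \textbf{38} (1985), 367--378.

\end{thebibliography}

\end{document}
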